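# The Lenard–Balescu law for mean-field particles holds below the time scale $N^{1/3}$ and fails at it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tagged particle in a Newtonian system of $N$ particles on the torus, with mean-field interaction and in thermal equilibrium. Lenard–Balescu theory predicts that its velocity diffuses, with an explicit coefficient, at all times $1\ll t\ll N$. We disprove this prediction and determine where it first breaks down. For every analytic potential of positive type it is correct when $1\ll t\ll N^{1/3}$. At $t=sN^{1/3}$ the diffusion coefficient acquires a correction of order $s^3$ that survives the limit $N\to\infty$. We compute the correction and show that it is strictly negative for a large class of potentials in every dimension. The proofs use a projection of the particle system on its empirical Fourier coefficients.

*Keywords:* particle systems, mean-field limit, Lenard–Balescu equation, plasma echo.
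*MSC:* 82C22, 82C40, 35Q83.

## 1 Introduction

A large system of weakly interacting Newtonian particles is described on bounded time intervals by the Vlasov equation [4]. Its slow thermalization is an effect of the next order in $1/N$. The accepted description of this effect is due to Lenard [13] and Balescu [2], and its justification from Newton's equations is a long-standing problem of kinetic theory.

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge1$, and let $V(x)=\sum_{q\in\mathbb Z^d}V_qe^{iq\cdot x}$ be a smooth, real, even potential with $V_0=0$. We consider particles $z_i=(x_i,v_i)\in\mathbb T^d\times\mathbb R^d$ with
$$\dot x_i=v_i,\qquad \dot v_i=-\frac1N\sum_{j=1}^N\nabla V(x_i-x_j),\qquad i=1,\dots,N.\tag{1}$$
The initial state is drawn from the invariant Gibbs measure
$$\mathrm P\propto\exp\Big(-\frac12\sum_i|v_i|^2-\frac1{2N}\sum_{i,j}V(x_i-x_j)\Big)dx\,dv .$$
Other temperatures reduce to this one by rescaling velocities, time and $V$. Let $M$ be the standard Gaussian density on $\mathbb R^d$, write $\hat q=q/|q|$, and define the dielectric function
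$$\varepsilon_q(v)=1+V_q\,\chi(i\hat q\cdot v),\qquad \chi(z)=\int_0^\infty\sigma e^{-\sigma^2/2-z\sigma}d\sigma .$$
According to Lenard–Balescu theory, $v_1$ behaves after an initial layer as a diffusion in the slow time $t/N$. This diffusion is reversible with respect to $M$ and has Dirichlet form
$$\mathcal D(g)=\sqrt{\frac\pi2}\sum_{q\ne0}\frac{V_q^2}{|q|}\int\frac{(q\cdot\nabla g(v))^2}{|\varepsilon_q(v)|^2}\,e^{-(\hat q\cdot v)^2/2}M(v)\,dv .\tag{2}$$
For times that are large but small compared with $N$, the prediction is therefore
$$D_N(t):=\frac N{2t}\,\mathrm E\big|g(v_1(t))-g(v_1(0))\big|^2\longrightarrow\mathcal D(g).\tag{3}$$

Rigorous results are few. The closest is that of Duerinckx and Saint-Raymond [7], who derived the Lenard–Balescu correction for a tagged particle near equilibrium on time scales $N^r$, for a range of exponents within $r<1/4$. Duerinckx [5] obtained a result of the same kind, with small $r$, away from equilibrium. Duerinckx and Winter [8] studied the well-posedness of the limit equation. Duerinckx and Le Bihan [6] reached times of order $N$ for a truncated model hierarchy. The question left open is whether the law persists for the particle system on all the scales $N^r$, $r<1$.

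We give a negative answer, with a sharp threshold. First, we prove (3) for all $1\ll t\ll N^{1/3}$, without any smallness condition on $V$. Second, we show that (3) is in general false at $t=sN^{1/3}$. We also deduce a failure at times of order $N$ when the positions are resampled at intervals $sN^{1/3}$. The limit of the unperturbed flow (1) at times of order $N$ is not determined here.

The scale $N^{1/3}$ is known in physics as Dupree's resonance-broadening time [9]. Adam, Laval and Pesme [1] argued formally that mode coupling on this scale modifies the quasilinear theory of one-dimensional plasma turbulence. We know of no earlier rigorous result of this type for (1).

Our Fourier representation resembles the projection idea of Belomestny and Schoenmakers [3]. Once the kernel is expanded in an orthonormal basis, the particles interact only through empirical coefficients, and the centred coefficients can be estimated on independent particles. In [3] this yields an algorithm for McKean–Vlasov equations on a fixed time interval. Here we expand the dynamics in those coefficients to all orders.

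Section 2 sets up the projected dynamics. The results are stated in Section 3 and applied to particular potentials in Section 4. Section 5 contains the proofs, and the appendix treats the linearized flow.

## 2 Projected particle dynamics

Put $e_{k,\xi}(x,v)=e^{i(k\cdot x+\xi\cdot v)}$ for $(k,\xi)\in\mathbb Z^d\times\mathbb R^d$. The centred empirical coefficients are
$$h_N(k,\xi)=\frac1N\sum_{j=1}^Ne_{k,\xi}(z_j)-1_{k=0}\,e^{-|\xi|^2/2}.$$
The force at $x$ equals $\sum_q iqV_qe^{-iq\cdot x}h_N(q,0)$. Hence, along (1) and with $h=h_N$,
$$\frac d{dt}e_{k,\xi}(z_1)=k\cdot\nabla_\xi e_{k,\xi}(z_1)-\sum_qV_q\,(q\cdot\xi)\,e_{k-q,\xi}(z_1)\,h(q,0),\tag{4}$$
$$\frac d{dt}h(k,\xi)=k\cdot\nabla_\xi h(k,\xi)-V_k\,(k\cdot\xi)\,e^{-|\xi|^2/2}h(k,0)-\sum_qV_q\,(q\cdot\xi)\,h(k-q,\xi)\,h(q,0).\tag{5}$$
Without the sum over $q$, (5) is the linearized Vlasov equation. We denote its flow by $h\mapsto h_t$.

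A *polynomial of degree $n$* is an expression
$$F(z,h)=\int e_{k_0,\xi_0}(z)\prod_{j=1}^nh(k_j,\xi_j)\,\Gamma(dk,d\xi),$$
where $\Gamma$ is a complex measure with finite moments of all orders. Here $h$ and $\nabla_\xi h$ are continuous and polynomially bounded. Setting $z=z_1$ and $h=h_N$ turns $F$ into a bounded function on phase space.

Let $(S_tF)(x,v,h)=F(x+tv,v,h_t)$, and let $L_0$ be the generator of this semigroup. Let $A$ be the derivation given by the sums in (4) and (5). On a monomial, $A$ sums the following operation over all factors $i\in\{0,\dots,n\}$ and all $q\neq0$: replace $k_i$ by $k_i-q$, and multiply by $-V_q(q\cdot\xi_i)h(q,0)$. We then say that factor $i$ is *hit*. The derivative of a polynomial along (1) is exactly
$$LF=L_0F+AF.$$

Fix a time horizon $T\ge1$. Set $\mu_n=0$ for $n\le3$ and $\mu_n=2^n/T$ for $n\ge4$. For $t\le T$ define
$$\Psi_0=g(v),\qquad\Psi_n(t)=\int_0^te^{-\mu_n(t-\tau)}S_{t-\tau}A\Psi_{n-1}(\tau)\,d\tau .\tag{6}$$
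Under the assumptions of the next section, $\Psi_n(t)$ is a polynomial of degree $n$, real on phase space. The terms $\Psi_1,\Psi_2,\Psi_3$ do not depend on $T$.

**Remark 1.** Stopping the undamped expansion at a fixed order and bounding the remainder by stationarity loses a power of $N$ when $T\asymp N^{1/3}$. The growing rates $\mu_n$ remove this loss. Damped Duhamel expansions combined with stationarity appear in Lukkarinen and Spohn [14], following Erdős and Yau [10]. Cut-offs that grow with the degree appear in Gubinelli and Perkowski [12].

## 3 Convergence analysis

We make the following assumptions.

**(AV)** The potential $V$ is real analytic and $V_q\ge0$ for all $q$.

**(AG)** The observable $g$ is real and $g(v)=\int e^{i\eta\cdot v}\,\tilde g(d\eta)$, where $\tilde g$ is a complex measure with a finite exponential moment.

Gaussians and trigonometric polynomials satisfy (AG). Under (AV), $|\varepsilon_q(v)|$ is bounded below uniformly in $q$ and $v$ (see the appendix). Constants $C$ depend only on $d$, $V$ and $g$.

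**Theorem 1.** *Assume (AV) and (AG). If $t_N\to\infty$ and $t_N=o(N^{1/3})$, then $D_N(t_N)\to\mathcal D(g)$.*

For nonzero $q,q'\in\mathbb Z^d$, write $q\sim q'$ if $\hat q=\hat q'$. Summing over ordered pairs, put
$$\mathcal C(g)=2\pi\sum_{q\sim q'}V_qV_{q'}V_{q+q'}^2\frac{|q|^3|q'|^3}{|q+q'|^2}\int\frac{(\hat q\cdot\nabla g)^2\,e^{-(\hat q\cdot v)^2}}{|\varepsilon_{q+q'}|^2}\,\operatorname{Re}\frac1{\varepsilon_q\overline{\varepsilon_{q'}}}\;M\,dv .\tag{7}$$

**Theorem 2.** *Assume (AV) and (AG). For every $s\in(0,1]$,*
$$\limsup_{N\to\infty}\Big|D_N(sN^{1/3})-\mathcal D(g)+\frac{s^3}{12}\,\mathcal C(g)\Big|\le Cs^{15/4}.$$
*In particular, if $\mathcal C(g)>0$, then for every sufficiently small fixed $s>0$,*
$$\limsup_{N\to\infty}D_N(sN^{1/3})<\mathcal D(g),\tag{8}$$
*and the Lenard–Balescu law (3) is false.*

**Remark 2.** The reflection $x\mapsto-x$ of all positions preserves $\mathrm P$ and the velocities, and it reverses time. Hence $\mathrm E[g(v_1(0))\varphi(v_1(t))]$ is symmetric in $g$ and $\varphi$. Suppose that $gM$ is a probability density, start (1) from the law $g(v_1)\mathrm P$, and let $g_N(t)M$ be the density of $v_1(t)$. Then
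$$D_N(t)=-\frac Nt\int g\,(g_N(t)-g)\,M\,dv .$$
By polarization, Theorem 1 says that $(N/t)(g_N(t)-g)$ converges to the linear Lenard–Balescu operator applied to $g$, when tested against functions satisfying (AG). Theorem 2 says that this fails at $t=sN^{1/3}$.

**Discussion.** The correction is a plasma echo [11] driven by thermal fluctuations. The tagged particle feels a second particle through the mode $q'$ at time $0$, and through the mode $q$ at time $\tau$. Phase mixing makes these two forces nearly uncorrelated. However, a third particle may deflect both through the mode $q+q'$ at time $\tau|q|/|q+q'|$, and this undoes the mixing. The result is a force correlation $-\mathcal C(g)\tau^2/N^2$. Its time integral competes with $\mathcal D(g)/N$ exactly when $\tau^3\asymp N$.

The effect requires collinear wave vectors. It concerns the mean-field limit in a fixed periodic box, and we make no claim about limits in which the volume also diverges.

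### 3.1 The kinetic time scale

Formal derivations of kinetic equations assume that correlations can be discarded after each of many long time steps. Theorem 2 shows that this procedure need not give the Lenard–Balescu equation. Modify (1) as follows: at each multiple of $T=sN^{1/3}$, keep the velocities and draw new positions from their Gibbs distribution. The modified dynamics preserves $\mathrm P$.

**Corollary 1.** *Assume (AV), (AG) and (8). For every sufficiently small $\tau>0$, the law of $(v_1(0),v_1(\tau N))$ under the modified dynamics does not converge, along any subsequence, to the corresponding law of the stationary Lenard–Balescu diffusion.*

*Proof.* The velocity vectors at the times $nT$ form a stationary Markov chain. By the reflection in Remark 2, its transition operator is a self-adjoint contraction. Since $1-x^n\le n(1-x)$ on $[-1,1]$, the spectral theorem gives
$$\tfrac12\mathrm E|g(v_1(nT))-g(v_1(0))|^2\le\frac{nT}N D_N(T).$$
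Take $n=\lfloor\tau N/T\rfloor$. The force has $L^2$ norm $O(N^{-1/2})$ by (9) below, so the increment over $[nT,\tau N]$ is $O(TN^{-1/2})=o(1)$ in $L^2$. Thus
$$\limsup_N\tfrac12\mathrm E|g(v_1(\tau N))-g(v_1(0))|^2\le\tau\limsup_ND_N(T).$$
For the Lenard–Balescu diffusion the same quantity is $\tau\mathcal D(g)+o(\tau)$ as $\tau\to0$. By (8), this is strictly larger for small $\tau$. ∎

## 4 Specific models

### 4.1 Weak interaction

Suppose that $\max_qV_q<1$. Since $|\chi(iu)|\le1$ for real $u$, we have $\operatorname{Re}\varepsilon_q>0$. For $q\sim q'$, the imaginary parts of $\varepsilon_q$ and $\varepsilon_{q'}$ have a nonnegative product. Hence $\operatorname{Re}(\varepsilon_q\overline{\varepsilon_{q'}})>0$, and every term of (7) is nonnegative.

It follows that $\mathcal C(g)>0$ whenever some pair $q\sim q'$ satisfies $V_qV_{q'}V_{q+q'}>0$ and $q\cdot\nabla g\not\equiv0$. For example, take the periodized Gaussian $V_q=ae^{-|q|^2}$, $q\ne0$, with $0<a\le1$. Then (8) holds in every dimension and for every nonconstant $g$ satisfying (AG), however small $a$ is.

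### 4.2 Interaction of arbitrary strength

Let $V_q=a$ for $0<|q|\le K$ and $V_q=0$ otherwise, where $a>0$ and $K\ge2$. In every nonzero term of (7) we have $\varepsilon_q=\varepsilon_{q'}$. The terms in which $q=q'$ is a coordinate vector show that $\mathcal C(g)>0$ for every nonconstant $g$. For this potential the law therefore fails at every temperature.

For a single cosine, $\mathcal C=0$, and Theorem 2 does not decide whether (3) holds at the scale $N^{1/3}$.

## 5 Proofs

Throughout, $1\le T\le N^{1/3}$ and $\gamma=T^3/N$. We write $\|\cdot\|$ for the norm of $L^2(\mathrm P)$ and put $\Delta_t=g(v_1(t))-g(v_1(0))$.

Let $\mathrm P_0$ be the law of independent particles with uniform positions and velocity density $M$. The density $w_N=d\mathrm P/d\mathrm P_0$ depends only on the positions and equals $Z_N^{-1}\exp(-\frac N2\sum_qV_q|h_N(q,0)|^2)$. Jensen's inequality gives $Z_N\ge e^{-V(0)/2}$. Therefore
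$$w_N\le C,\qquad \mathrm E|h_N(q,0)|^2\le C/N.\tag{9}$$

The following lemma is proved in the appendix. For a measure $\nu$ on $\mathbb R^d$ put $\|\nu\|_c=\int e^{3c|\zeta|}|\nu|(d\zeta)$.

**Lemma 1.** *There are measures $\nu_{k,\xi,t}$ such that*
$$h_t(k,\xi)=\int h(k,\xi+tk+\zeta)\,\nu_{k,\xi,t}(d\zeta).$$
*For sufficiently small $c\in(0,1]$ they have the following properties.*

*(i) $\|\nu_{k,\xi,t}\|_c\le C$.*

*(ii) If $k\cdot\xi\ge0$, then $\|\nu_{k,\xi,t}-\delta_0\|_c\le Ce^{-|\xi|}$.*

*(iii) Fix $k\neq0$, let $\xi=y\hat k$, and let $y+t|k|\to+\infty$. If $y=0$, or if $y\to-\infty$, then $\nu_{k,\xi,t}$ converges in $\|\cdot\|_c$ to a measure $\nu$ on the line $\mathbb Rk$. The transform $\int e^{iv\cdot\zeta}\nu(d\zeta)$ equals $1/\varepsilon_k(v)$ in the first case and $\overline{\varepsilon_k(v)}/\varepsilon_k(v)$ in the second.*

We call $\zeta$ a *shift*. We fix $c$ so small that also $\sum_qV_qe^{3c|q|}<\infty$ and $\|\tilde g\|_c<\infty$.

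### 5.1 Tree expansion

Iterating (6) gives
$$\Psi_m(t)=\int_{t>a_1>\dots>a_m>0}e^{-\sum_j(\mu_j-\mu_{j-1})a_j}\;S_{a_m}A\,S_{a_{m-1}-a_m}A\cdots S_{a_1-a_2}A\,g\;da .$$
Since $a_j\le T$, the exponential weight is at most $e^7\prod_je^{-2^{j-1}a_j/T}$.

The $j$-th application of $A$ hits a factor $p(j)\in\{0,\dots,j-1\}$ and creates the factor $j$, with a wave vector $q_j\ne0$. We call $p(j)$ its parent, $a_j$ its age and $j$ its level. The semigroup $S_t$ acts on each factor separately. We may therefore apply Lemma 1 once to each maximal interval during which a given factor is not hit, which produces at most $2m$ shifts.

Thus $\Psi_m(t)$ is a sum over $p$ and $q_1,\dots,q_m$, and a weighted integral over the ages, $\eta$ and the shifts, of
$$\prod_{j=1}^m(-V_{q_j}\alpha_j)\;e_{K_0,\eta+X_0}(z)\prod_{j=1}^mh(K_j,X_j+\zeta_j).\tag{10}$$
Here $\zeta_j$ is the total shift of factor $j$ and, with $q_0=0$,
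$$K_j=q_j-\sum_{i:\,p(i)=j}q_i,\qquad X_j=a_jq_j-\sum_{i:\,p(i)=j}a_iq_i .\tag{11}$$
In particular, $\sum_{j\ge0}K_j=0$ and $\sum_{j\ge0}X_j=0$.

The amplitude $\alpha_j$ is the scalar product of $q_j$ with the $\xi$-argument of the parent when it is hit. With $i=p(j)$,
$$\alpha_j=q_j\cdot\Big((a_i-a_j)q_i-\sum_{l<j:\,p(l)=i}(a_l-a_j)q_l+\zeta'\Big).\tag{12}$$
Here $\zeta'=\eta$ if $i=0$, and otherwise $\zeta'$ is the shift accumulated so far by factor $i$. In particular, $\alpha_1=q_1\cdot\eta$. Let $\Theta$ be one plus the sum of the norms of $\eta$, all the $q_j$ and all the shifts. Then
$$\prod_{j=1}^m|\alpha_j|\le T^{m-1}\Theta^{2m}\le(Cm)^{2m}\,T^{m-1}e^{c\Theta}.\tag{13}$$

### 5.2 Moment bounds

Write each $h_N$ as an average of $N$ centred terms, and expand a product of $n$ such factors. A choice of particle labels defines a *pattern* $\pi$. It consists of the set $B_0$ of factors with label $1$, which may be empty, and the partition of the other factors into blocks $B_1,\dots,B_b$ with equal labels. Let $b_1$ be the number of singletons among $B_1,\dots,B_b$. We write $\xi_B=\sum_{j\in B}\xi_j$, and likewise $X_B$.

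**Lemma 2.** *Let $w=1$ or $w=w_N$. The contribution $I_\pi$ of a pattern to $\mathrm E_0[w\,e_{k_0,\xi_0}(z_1)\prod_{j=1}^nh_N(k_j,\xi_j)]$ satisfies*
$$|I_\pi|\le(Cn)^n\,N^{b-b_1/2-n}\prod_{l=1}^be^{-|\xi_{B_l}|}.$$
*If $w=1$ and $b_1>0$, then $I_\pi=0$.*

*Proof.* Integrate the velocities first. Particle $1$ gives a factor bounded by $2^n$. A block $B$ gives a sum of $2^{|B|}$ characters of one position. The coefficient of each is zero or, up to sign, a product of factors $e^{-|\xi_{B'}|^2/2}$ over a partition of $B$. Since $e^{-x^2/2}\le e^{1/2}e^{-|x|}$, each coefficient is at most $C^{|B|}e^{-|\xi_B|}$.

A singleton $\{j\}$ with label $i$ gives $1_{k_j\ne0}\,e^{ik_j\cdot x_i}e^{-|\xi_j|^2/2}$, which has mean zero under $\mathrm P_0$. This proves the last assertion.

Now fix the labels of the larger blocks, in at most $N^{b-b_1}$ ways, and sum the product of the singleton characters over the remaining distinct labels. Two such products are orthogonal unless they use the same set of labels. The sum therefore has $L^2(\mathrm P_0)$ norm at most $(b_1!\,N^{b_1})^{1/2}$. The claim follows because $w\le C$. ∎

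Consider a product $\Psi_m(t)\Psi_{m'}(t')$ with $m,m'\ge1$. It has $n=m+m'$ factors $h(K_j,\xi_j)$, where $\xi_j=X_j+\zeta_j$. Define $W_{m,m'}(t,t')$ by inserting (10) twice and summing over all pairings of these factors, with the following two rules. A pair $\{i,j\}$ is replaced by
$$1_{K_i+K_j=0}\,e^{-|\xi_i+\xi_j|^2/2}-1_{K_i=K_j=0}\,e^{-(|\xi_i|^2+|\xi_j|^2)/2}.\tag{14}$$
The two factors that depend on $z$ are together replaced by
$$\int\exp\Big(iv\cdot\Big(\eta+\eta'-\sum_{j=1}^nX_j\Big)\Big)M(v)\,dv .\tag{15}$$
The quantity $W_{m,m'}$ does not involve $N$, and it vanishes for odd $n$.

**Lemma 3.** *For $t,t'\le T$ and $m\geq1$,*
$$\|\Psi_m(t)\|\le(Cm)^{Cm}\,2^{-m^2/8}\,T^{-1}\gamma^{m/2}.\tag{16}$$
*If $n=m+m'\le4$, then*
$$\mathrm E[\Psi_m(t)\Psi_{m'}(t')]=N^{-n/2}W_{m,m'}(t,t')+O(T^{-5/2}\gamma^{n/2}).\tag{17}$$

*Proof.* Fix the two parent maps and a pattern. Apply Lemma 2, the bound (13), and the inequality $e^{-|X+\zeta|}\le e^{-c|X|}e^{c|\zeta|}$. By Lemma 1(i), integration over the shifts and over $\eta,\eta'$ costs at most $C^n$. It remains to integrate $\prod_{l=1}^be^{-c|X_{B_l}|}$ over the ages.

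Form a graph with vertices $B_0,\dots,B_b$, placing both factors $0$ in $B_0$. For each $j$, draw an edge between the blocks of $j$ and $p(j)$. The graph is connected, because following parents leads to $0$. By (11), $X_B$ is a signed sum of the vectors $a_jq_j$ over the edges that join $B$ to other vertices.

Choose a spanning tree, and integrate the ages of its $b$ edges in order of increasing distance from $B_0$. At each step the current age occurs in exactly one remaining factor $e^{-c|X_B|}$, and
$$\int_{\mathbb R}e^{-c|aq+Y|}\,da\le2/c\qquad(q\in\mathbb Z^d\setminus\{0\},\ Y\in\mathbb R^d).$$
Each of the other $n-b$ ages gives at most $T2^{1-\ell}$, where $\ell$ is its level. The sum over the wave vectors costs $C^n$. The contribution of the pattern is thus at most
$$(Cn)^{Cn}\,T^{n-2}N^{-b_1/2}(T/N)^{n-b}\prod2^{1-\ell}
=(Cn)^{Cn}\,T^{-2}\gamma^{n/2}\,T^{-b_1/2}(T/N)^{\varrho/2}\prod2^{1-\ell}.\tag{18}$$
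The product runs over the edges outside the tree, and $\varrho=n+b_1-2b\ge0$. The number of parent maps and patterns is at most $(Cn)^{Cn}$.

To prove (16), we may work under $\mathrm P_0$, by (9). Take $m'=m$. Only $b_1=0$ contributes, so at least $m$ edges lie outside the tree. Each level occurs at most twice, and hence $\prod2^{1-\ell}\le2^{m-m^2/4}$. This gives (16).

To prove (17), take $w=w_N$. We have $b_1=\varrho=0$ exactly when $B_0$ contains no factor $h$ and all other blocks are pairs. By (18), every other pattern contributes $O(T^{-5/2}\gamma^{n/2})$.

For a pairing, the velocity integration leaves a bounded number of characters of at most three positions. By exchangeability, the $\mathrm P$-mean of such a character differs by $O(1/N)$ from the mean of the corresponding product of empirical averages. By (9), it is therefore $O(N^{-1/2})$ unless the character is trivial. So we may replace $\mathrm P$ by $\mathrm P_0$, and the number of label choices by $N^{n/2}$, with total error $O(N^{-1/2}T^{-2}\gamma^{n/2})$. What remains is $N^{-n/2}W_{m,m'}$. ∎

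### 5.3 The remainder

**Lemma 4.** *For $t\le T$,*
$$\|\Delta_t-\Psi_1(t)-\Psi_2(t)-\Psi_3(t)\|\le CT^{-1}\gamma^2.$$

*Proof.* By (6),
$$(\partial_t-L)\Psi_n=A\Psi_{n-1}-A\Psi_n-\mu_n\Psi_n\quad(n\ge1),\qquad(\partial_t-L)\Psi_0=-A\Psi_0 .$$
Differentiation under the integrals is justified by the exponential moments in (10). Let $Z(\cdot)$ be the trajectory of (1). Integrating the derivative of $\tau\mapsto\sum_{n=0}^m\Psi_n(\tau)(Z(t-\tau))$ gives
$$\Delta_t=\sum_{n=1}^m\Psi_n(t)+\int_0^t\Big(A\Psi_m(\tau)+\sum_{n=4}^m\mu_n\Psi_n(\tau)\Big)(Z(t-\tau))\,d\tau .$$
Using $|h_N|\le2$ and (13), and integrating every age against its exponential weight, we obtain
$$|A\Psi_m(\tau)|\le(Cm)^{Cm}\,T^{2m}\,2^{-m(m-1)/2}.$$
This tends to zero as $m\to\infty$ with $N$ and $T$ fixed. Since the flow preserves $\mathrm P$, the norm in the statement is at most
$$\sum_{n\ge4}(1+2^n)\sup_{\tau\le T}\|\Psi_n(\tau)\| .$$
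The claim now follows from (16) and $\gamma\le1$. ∎

### 5.4 Evaluation of the pairings

**Lemma 5.** *Let $t=\theta T$ and $t'=\theta'T$, with fixed $0<\theta'\le\theta\le1$. Then*
$$\lim_{T\to\infty}T^{-1}W_{1,1}(t,t')=2\theta'\,\mathcal D(g),\tag{19}$$
$$\limsup_{T\to\infty}\Big|T^{-4}W_{3,1}(t,t')+\frac{\theta^3\theta'}3\,\mathcal C(g)\Big|\le C\theta'^2 .\tag{20}$$

*Proof.* By the proof of Lemma 3, the part of $W_{m,m'}$ with given wave vectors is bounded, with absolute values inside the integrals, by
$$C\,T^{3n/2-2}\prod_jV_{q_j}e^{c|q_j|}.\tag{21}$$
By dominated convergence we may therefore fix the wave vectors.

The same proof has exponential weight to spare. It shows that we may discard, or restore, the region where $\eta$, $\eta'$, a shift, or $X_B$ for some pair $B$ exceeds $T^{1/4}$ in norm. We write $\approx$ for equality up to $O(T^{1/4})$, with constants depending on the wave vectors. Each pair $\{i,j\}$ then imposes
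$$K_i+K_j=0,\qquad X_i+X_j\approx0 .\tag{22}$$
We shall use $\varepsilon_{-k}=\overline{\varepsilon_k}$ and the identities
$$\int(q\cdot\eta)\,e^{iv\cdot\eta}\,\tilde g(d\eta)=-iq\cdot\nabla g(v),\tag{23}$$
$$\int_{\mathbb R}e^{-|\sigma k+\zeta|^2/2-i\sigma k\cdot v}\,d\sigma=\frac{\sqrt{2\pi}}{|k|}\,e^{-(\hat k\cdot v)^2/2}\,e^{iv\cdot\zeta}\qquad(\zeta\in\mathbb Rk).\tag{24}$$

*Proof of (19).* The two factors have wave vectors $q,-q$ and ages $a\le t$, $a'\le t'$, and $X_B=(a-a')q$. Up to $o(T)$, we may assume $\sqrt T\le a'\le t'-\sqrt T$, replace both shift measures by their limits in Lemma 1(iii), and integrate $a$ over $\mathbb R$. By (23) and (24), each value of $a'$ contributes
$$V_q^2\int(q\cdot\nabla g)^2\,\frac{\sqrt{2\pi}}{|q|}\,e^{-(\hat q\cdot v)^2/2}\,|\varepsilon_q|^{-2}M\,dv .$$
The sum over $q$ is $2\mathcal D(g)$.

*Proof of (20).* Number the factors of $\Psi_3(t)$ by $1,2,3$ and the factor of $\Psi_1(t')$ by $4$. Thus $t>a_1>a_2>a_3$ and $a_4<t'$.

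Put $Q=2\sum_j|q_j|$. By (21) with $Qt'$ in place of $T$, the region $a_1\le Qt'$ contributes $O(t'^4)$ after summation over the wave vectors. We may therefore assume $a_1>Qt'$. For large $T$ this has the following consequence:

$(*)$ No relation $a_1q_1\approx\sum_{j\in I}\pm a_jq_j$, with $I\subset\{2,3,4\}$, can hold if $a_j\le t'+O(T^{1/4})$ for all $j\in I$.

Moreover, a term in which $\alpha_2\approx0$ or $\alpha_3\approx0$ is $O(T^{13/4})$ and can be neglected. We examine the three pairings.

*Pairing $\{1,3\},\{2,4\}$.* If $p(3)\ne2$, then (22) gives $a_2\approx a_4$. Since $a_3<a_2$, the relation $X_1+X_3\approx0$ contradicts $(*)$. If $p(3)=2$ and $p(2)=1$, adding the two constraints gives $a_1q_1+a_4q_4\approx0$, again contrary to $(*)$. If $p(3)=2$ and $p(2)=0$, then $q_3=-q_1$ and $a_1\approx a_3$. Hence $a_1\approx a_2$, and $\alpha_2\approx0$ by (12).

*Pairing $\{1,2\},\{3,4\}$.* Here $a_3\approx a_4$. If $p(2)=1$, then $X_1+X_2$ equals $a_1q_1$ or $a_1q_1-a_3q_3$, which $(*)$ excludes. If $p(2)=p(3)=0$, then $a_1\approx a_2$ and $\alpha_2\approx0$.

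There remain the two terms with $p(2)=0$ and $p(3)\in\{1,2\}$. They cancel to leading order, as follows. In both, $q_3=q_1+q_2$. Let $\xi_1^*,\xi_2^*$ be the $\xi$-arguments of factors $1,2$ at the third application of $A$. By (22),
$$\xi_1^*\approx(a_1-a_3)q_1\approx-(a_2-a_3)q_2\approx-\xi_2^*,$$
and these vectors have length of order $T$. After the hit, factors $1,2$ have wave vectors $(-q_2,q_2)$ if $p(3)=1$, and $(q_1,-q_1)$ if $p(3)=2$. In either case Lemma 1(ii) applies to both factors, so their remaining shift measures may be replaced by $\delta_0$.

The pair $\{1,2\}$ then gives $e^{-|\xi_1^*+\xi_2^*|^2/2}$ in both terms. The two integrands now differ only in $\alpha_3$, whose two values add up to $q_3\cdot(\xi_1^*+\xi_2^*)\approx0$. Their sum is negligible.

*Pairing $\{1,4\},\{2,3\}$.* The choice $p(3)=2$ is impossible, because it gives $K_2+K_3=q_2\ne0$. Hence $q_3=-q_2$ and $a_2\approx a_3$. If $p(2)=p(3)$, then $X_1+X_4\approx a_1q_1+a_4q_4$, which $(*)$ excludes. So one of the factors $2,3$ has parent $1$ and the other has parent $0$.

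Call their ages $a$ and $a'$, respectively. The two possibilities correspond to $a>a'$ and $a<a'$, and we combine them into one integral. Write $q=q_1$, $q'=q_4$ and $k=q+q'$. By (22), the factor of age $a$ has wave vector $k$ and the other has wave vector $-k$. Moreover,
$$X_1+X_4=(a_1-a)q-(a-a_4)q',\qquad X_2+X_3=(a-a')k .$$
By $(*)$ we have $a>a_4$. Since $a_1-a_4$ is of order $T$, the constraint $X_1+X_4\approx0$ forces $q\sim q'$ and
$$a_1-a\approx\frac{|q'|}{|k|}(a_1-a_4).$$
By (12), both $\alpha_2$ and $\alpha_3$ are $\approx|k||q|(a_1-a)$. Therefore
$$\alpha_2\alpha_3=|q|^2|q'|^2(a_1-a_4)^2+O(T^{5/4}).$$

Integrating $a$ and $a'$ first shows that the region $a_4\le\sqrt T$ contributes $o(T^4)$. Outside this region, Lemma 1(iii) applies to all five shifts:

- Factor $1$, before it is hit, starts from $\xi=0$ and gives $1/\varepsilon_q$.
- After the hit it has wave vector $-q'$, and its argument moves from $\approx(a-a_4)q'$ to $\approx-a_4q'$. This gives $\varepsilon_{q'}/\overline{\varepsilon_{q'}}$.
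- Factor $4$ gives $1/\varepsilon_{q'}$.
- Factors $2$ and $3$ together give $|\varepsilon_k|^{-2}$.

We now extend the integrals over $a'$ and $a$ to $\mathbb R$ and apply (24) to each. By (23), the product $\alpha_1\alpha_4$ gives $-|q||q'|(\hat q\cdot\nabla g)^2$. For fixed $a_1$ and $a_4$, the result is $(a_1-a_4)^2$ times
$$-2\pi\,V_qV_{q'}V_k^2\,\frac{|q|^3|q'|^3}{|k|^2}\int\frac{(\hat q\cdot\nabla g)^2\,e^{-(\hat q\cdot v)^2}}{\varepsilon_q\overline{\varepsilon_{q'}}\,|\varepsilon_k|^2}\,M\,dv .$$
By symmetry in $q$ and $q'$, these coefficients sum to $-\mathcal C(g)$. Finally, the integral of $(a_1-a_4)^2$ over $0<a_4<t'$, $Qt'<a_1<t$ equals $t^3t'/3+O(Q^3t'^2T^2)$. This proves (20). ∎

### 5.5 Proof of Theorem 1

Take $T=t_N$, so that $T\to\infty$ and $\gamma\to0$. Note that
$$D_N(T)=\frac{T^2\|\Delta_T\|^2}{2\gamma}.\tag{25}$$
By Lemma 4 and (16), $\|\Delta_T-\Psi_1(T)\|\le CT^{-1}\gamma$. By (17) and (19), $T^2\|\Psi_1(T)\|^2/(2\gamma)\to\mathcal D(g)$. The theorem follows. ∎

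### 5.6 Proof of Theorem 2

Take $T=sN^{1/3}$, so that $\gamma=s^3$ is fixed. Fix an integer $J\ge1$ and put $t_j=jT/J$. Stationarity gives $\|\Delta_{t_j}-\Delta_{t_1}\|=\|\Delta_{t_{j-1}}\|$. Expanding the square and summing over $j$, we get
$$\|\Delta_T\|^2=\sum_{j=1}^J\Big(2\,\mathrm E[\Delta_{t_j}\Delta_{t_1}]-\|\Delta_{t_1}\|^2\Big).\tag{26}$$

Insert the expansion of Lemma 4 in $T^2\,\mathrm E[\Delta_{t_j}\Delta_{t_1}]$. By (16), the remainders and all products of total degree at least five contribute $O(\gamma^{5/2})$. By (17), the products of total degree three contribute $o(1)$ as $N\to\infty$.

For $m\le3$ we may apply (16) with horizon $t_1$, which gives
$$\|\Psi_m(t_1)\|\le CJ^{1-3m/2}\,T^{-1}\gamma^{m/2}.$$
Hence the products $\Psi_2(t_j)\Psi_2(t_1)$ and $\Psi_1(t_j)\Psi_3(t_1)$ contribute $O(\gamma^2J^{-2})$. The two remaining products are evaluated by (17) and Lemma 5. Altogether,
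$$T^2\,\mathrm E[\Delta_{t_j}\Delta_{t_1}]=\frac{2\gamma}J\,\mathcal D(g)-\frac{\gamma^2j^3}{3J^4}\,\mathcal C(g)+O\big(\gamma^2J^{-2}+\gamma^{5/2}\big)+o(1),$$
where the constant in $O(\cdot)$ is independent of $j$, $J$ and $s$.

Substitute this in (26), and use (25) and $\sum_{j\le J}j^3=J^4/4+O(J^3)$. We obtain
$$D_N(T)=\mathcal D(g)-\frac\gamma{12}\,\mathcal C(g)+O\big(\gamma/J+J\gamma^{3/2}\big)+o(1).$$
The choice $J=\lceil\gamma^{-1/4}\rceil$ makes the error $O(\gamma^{5/4})=O(s^{15/4})$. ∎

## 6 Appendix

### 6.1 The linearized flow

We first verify the classical stability condition of Penrose [15]. For $\operatorname{Re}z>0$, integration by parts gives $\chi(z)=\mathrm E[U^2/(z^2+U^2)]$, with $U$ standard normal. This is real only for real $z$, and it is then positive. On the imaginary axis,
$$\operatorname{Im}\chi(iu)=-\sqrt{\pi/2}\;u\,e^{-u^2/2},\qquad\chi(0)=1 .$$
Thus $1+a\chi$ has no zero in $\operatorname{Re}z\ge0$ for any $a\ge0$.

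Two integrations by parts give $|\chi(z)|\le C(1+|z|)^{-2}$ for $\operatorname{Re}z\ge-1$. By compactness, there is $c_1\in(0,1]$ such that $|1+V_k\chi(z)|\ge c_1$ for all $k$ and all $z$ with $\operatorname{Re}z\ge-c_1$. Inversion along the line $\operatorname{Re}z=-c_1$ shows that $1/(1+V_k\chi)$ is the Laplace transform of a measure $G_k$ on $[0,\infty)$. This measure is $\delta_0$ plus a density bounded by $Ce^{-c_1\sigma}$.

*Proof of Lemma 1.* Take $3c<c_1$. For $k=0$ put $\nu=\delta_0$. For $k\ne0$, Duhamel's formula reads
$$h_t(k,\xi)=h(k,\xi+tk)-V_k\int_0^tk\cdot(\xi+\tau k)\,e^{-|\xi+\tau k|^2/2}\,h_{t-\tau}(k,0)\,d\tau .$$
At $\xi=0$ this is a Volterra equation, with solution
$$h_t(k,0)=\int_{[0,t|k|]}h(k,tk-\sigma\hat k)\,G_k(d\sigma).$$
The representation in the lemma therefore holds with
$$\int\varphi\,d\nu_{k,\xi,t}=\varphi(0)-V_k\int_0^tk\cdot(\xi+\tau k)\,e^{-|\xi+\tau k|^2/2}\int_{[0,(t-\tau)|k|]}\varphi(-\xi-\tau k-\sigma\hat k)\,G_k(d\sigma)\,d\tau .$$
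Consequently,
$$\|\nu_{k,\xi,t}-\delta_0\|_c\le C\int_0^\infty e^{-|\xi+\tau k|^2/4}\,|k|\,d\tau .$$
This proves (i). It also proves (ii), since $|\xi+\tau k|^2\ge|\xi|^2+\tau^2|k|^2$ when $k\cdot\xi\ge0$.

For $\xi=y\hat k$, substitute $\sigma'=y+\tau|k|$. Then $\nu_{k,\xi,t}-\delta_0$ is the image, under $\zeta=-(\sigma+\sigma')\hat k$, of the measure
$$-V_k\,\sigma'e^{-\sigma'^2/2}\,d\sigma'\,G_k(d\sigma)\quad\text{restricted to}\quad\{\sigma'\ge y,\ \sigma+\sigma'\le y+t|k|\}.$$
The convergence in (iii) follows by dominated convergence. With $y=0$ or $y=-\infty$, the transform of the limit is
$$1-\frac{V_k}{\varepsilon_k(v)}\int_y^\infty\sigma'e^{-\sigma'^2/2-i\sigma'\hat k\cdot v}\,d\sigma' .$$
The integral multiplied by $V_k$ equals $\varepsilon_k-1$ for $y=0$, and $\varepsilon_k-\overline{\varepsilon_k}$ for $y=-\infty$. This gives the two stated values. ∎
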